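\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,microtype}

\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{thm}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Spherical Configurations in Dense Sets: \\ A characterization in the integer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite set $X\subseteq\Z^n$ occurs at all large scales, up to a congruence condition on the scale, in every dense subset of a lattice of high enough dimension if and only if $X$ lies on a sphere. We also prove the Euclidean analogue for all spherical sets with algebraic coordinates.
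\end{abstract}
\maketitle

\setlength{\parskip}{3pt}

\section{Introduction}

Furstenberg, Katznelson and Weiss \cite{FKW} proved that a planar set of positive upper density realizes all large distances. Bourgain \cite{B} extended this from pairs of points to non-degenerate simplices, and Magyar \cite{M1,M2} obtained the corresponding theorems in the integer lattice. A central problem of the subject is to decide which finite configurations behave in this way.

The upper Banach density of a set $A\subseteq\Z^d$, or of a measurable set $A\subseteq\R^d$, is
\[
\delta^*(A)=\limsup_{\ell\to\infty}\,\sup_x\,\ell^{-d}\,|A\cap(x+[0,\ell)^d)|.
\]
A finite set $X\subseteq\R^n$ is \emph{spherical} if some point is equidistant from all points of $X$. Graham \cite{Gr} showed that if $X$ is not spherical, then in every dimension some set of positive density avoids arbitrarily large dilates of $X$. The question is whether this is the only obstruction, once $d$ is large in terms of $X$ alone. It is the density counterpart of Graham's conjecture in Euclidean Ramsey theory; see \cite{Gr,LM,LMP}. We do not consider the coloring problem, in which the dimension may grow with the number of colors.

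The widest class for which we know of a positive answer, in either $\Z^d$ or $\R^d$, consists of products of simplices, treated by Lyall and Magyar \cite{LM}. A planar subset of such a product lies on two parallel lines. Their theorem therefore misses the regular pentagon and every cyclic quadrilateral without parallel sides. Ziegler \cite{Z} found approximate copies of arbitrary configurations. Over finite fields, Lyall, Magyar and Parshall \cite{LMP} handled spherical sets with one affine relation, and Sun \cite{Su} handled general spherical sets over prime fields by higher order Fourier analysis.

In this note we settle the question in the lattice. We build on the proof by Lyall, Magyar, Newman and Woolfitt \cite{LMNW} of the $\ell^2$ bound for the discrete spherical maximal function. They write the sphere as an integral of quadratic phases, take absolute values inside, and sort the Farey arcs according to whether the denominator divides $\lcm\{1,\dots,2^j\}$. This produces a gain at a single scale from upper bounds alone. That feature is what we need, since no asymptotic formula is available for the exponential sums that count copies of $X$ in an arbitrary set.

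We apply their argument to the number of copies of $X$, viewed as a function of the squared scale. The required upper bound, which they get from Plancherel's theorem and Gauss sums, here comes from a new multilinear estimate, Proposition \ref{Finite}. The scales are then combined by an ergodic theorem, which takes the place of their almost orthogonality argument.

We prove the following.

\begin{thm}\label{Thm1}
Let $X\subseteq\Z^n$ be finite.
\begin{enumerate}
\item[(i)] If $X$ is spherical, there are integers $d_0=d_0(X)$ and, for each $\delta>0$, $q=q(X,\delta)$ with the following property. If $d\geq d_0$ and $A\subseteq\Z^d$ has $\delta^*(A)\geq\delta$, then $A$ contains an isometric copy of $\la qX$ for all sufficiently large $\la$ with $\la^2\in\N$.
\item[(ii)] If $X$ is not spherical, then in every dimension there is a set of positive density for which this conclusion fails for every $q$.
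\end{enumerate}
\end{thm}

\begin{thm}\label{Thm2}
Let $X\subseteq\R^n$ be a finite spherical set with algebraic coordinates. If $d\geq d_0(X)$, then every measurable $A\subseteq\R^d$ with $\delta^*(A)>0$ contains an isometric copy of $\la X$ for all sufficiently large real $\la$.
\end{thm}

Part (ii) of Theorem \ref{Thm1} is the known obstruction, included for completeness. Theorem \ref{Thm2} covers all regular polygons and regular polytopes. Our method does not reach Euclidean configurations in which a ratio of two distances is transcendental, and the value it gives for $d_0$ is very large.

\section{Key estimates at a single scale}

We write $e(t)=e^{2\pi it}$, and $\E$ for the average over a finite set. The notation $A\ll B$ allows a constant depending on the configuration and on the integer $L$ introduced below.

We first select a linear family of copies of $X$. Let $X=\{x_1,\dots,x_k\}\subseteq\Z^n$ be spherical, with $k\geq2$. The equations for a center are linear, so there is a rational center $x_0$. Choose $\kappa_0\in\N$ such that the vectors $v_i=\kappa_0(x_i-x_0)$ are integral, and let $r$ be the common value of $|v_i|^2$. Consider the Hurwitz--Radon matrices
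\[
J_a=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(a-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(n-a)},\qquad 1\leq a\leq n.
\]
They have size $D=2^n$, are symmetric, anticommute, and square to the identity. Hence $\rho(v)=\sum_a v^{(a)}J_a$ is symmetric and $\rho(v)^2=|v|^2I$ for $v=(v^{(1)},\dots,v^{(n)})\in\R^n$. Put $R_i=\rho(v_i)$.

A $D\times D$ matrix will always act on $\R^{DL}=(\R^D)^L$ block by block. Since $|R_im-R_lm|=|m|\,|v_i-v_l|$, we see that
\begin{equation}\label{copy}
\{x+R_1m,\dots,x+R_km\}\ \text{ is an isometric copy of }\ |m|\kappa_0X.
\end{equation}
Thus a single equation, $|m|=\la$, fixes the scale.

More generally, call integer $D\times D$ matrices $R_1,\dots,R_k$ \emph{admissible}, with respect to an integer matrix $\Pi$, if for some integer $r$
\begin{equation}\label{adm}
\det(R_i-R_l)\neq0\quad(i\neq l)\qquad\text{and}\qquad R_i\Pi R_i^T=r\Pi\quad(1\leq i\leq k).
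\end{equation}
The matrices above are admissible with $\Pi=I$. The second condition in \eqref{adm} is the only place where we use that $X$ is spherical.

A \emph{correlation sequence} is a function on $\Z^{DL}$ of the form
\[
\Phi(m)=\int\prod_{i=1}^kf_i(T^{R_im}\omega)\,d\mu(\omega),
\]
where $T$ is a measure preserving action of $\Z^{DL}$ on a probability space and $|f_i|\leq1$. If $\Phi$ is a correlation sequence, then so is $m\mapsto\Phi(m_0+tm)$ for $m_0\in\Z^{DL}$ and $t\in\N$.

Following \cite{LMNW}, let $q_j=\lcm\{1,\dots,2^j\}$. Let $\psi_{j,\la}$ be the uniform probability measure on
\[
\{t\in q_j\Z:\ |t|\leq2^{-j}\la^2\}.
\]

\begin{propn}\label{MainProp}
Let $R_i=\rho(v_i)$, let $L$ be large enough in terms of $X$, and let $d=DL$. For every correlation sequence $\Phi$, every $j\geq1$ and every $\la$ with $\la^2\in\N$,
\[
\Bigl|\sum_{|m|=\la}\Phi(m)-\sum_{m\in\Z^d}\Phi(m)\,\psi_{j,\la}(|m|^2-\la^2)\Bigr|\ll2^{-j}\la^{d-2}.
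\]
\end{propn}

This rests on an estimate in finite groups, whose exponent grows linearly with the number of blocks.

\begin{propn}\label{Finite}
Let $R_1,\dots,R_k$ be admissible with respect to $\Pi$. There is $c_0>0$, depending only on these matrices, with the following property. Let $L,M\in\N$ and $Y=(\Z/M\Z)^{DL}$, let $S$ be a symmetric integer $D\times D$ matrix, and let $\alpha\in Y$. Then for all functions $g_i$ on $Y$ with $|g_i|\leq1$,
\begin{equation}\label{finite}
\Bigl|\E_{x,m\in Y}\,e\Bigl(\frac{m\cdot Sm+\alpha\cdot m}{M}\Bigr)\prod_{i=1}^kg_i(x+R_im)\Bigr|\ll\Bigl(\frac{M}{\gcd(M,\tr\Pi S)}\Bigr)^{-c_0L}.
\end{equation}
\end{propn}

Proposition \ref{Finite} belongs to the true complexity problem of Gowers and Wolf \cite{GW}; see \cite{HHL}, and see Manners \cite{Ma} for polynomial bounds. Here a quadratic phase must be detected even though the points may satisfy relations of higher degree, and we give a direct proof.

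Section \ref{S3} deduces Theorem \ref{Thm1} from Proposition \ref{MainProp}. The two propositions are proved in Sections \ref{S4} and \ref{S5}, and Theorem \ref{Thm2} in Section \ref{S6}.

\section{Proof of Theorem \ref{Thm1}}\label{S3}

\subsection{Two facts from ergodic theory}

The first is the norm convergence theorem of Tao, in the form proved by Austin \cite{A}. If $T_1,\dots,T_k$ are commuting measure preserving actions of $\Z^d$ on a probability space and $f_1,\dots,f_k$ are bounded, then the averages of $\prod_if_i\circ T_i^m$ along any F\o lner sequence converge in $L^2$. The limit does not depend on the sequence.

The second is a standard uniform version of multiple recurrence.

\begin{lem}\label{Rec}
There are $H\in\N$ and $\gamma>0$, depending only on $k$ and $\delta$, such that
\[
\sum_{t=1}^H\mu(U_1^{-t}E\cap\dots\cap U_k^{-t}E)\geq\gamma
\]
whenever $U_1,\dots,U_k$ are commuting measure preserving transformations of a probability space and $\mu(E)\geq\delta$.
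\end{lem}

\begin{proof}
By the multidimensional Szemer\'edi theorem \cite{FK}, there is $H$ such that every subset of $\{1,\dots,H\}^k$ of density at least $\delta/2$ contains points $a,a+te_1,\dots,a+te_k$ with $1\leq t\leq H$. For $\omega$ in a set of measure at least $\delta/2$, the set $\{a:U_1^{a_1}\cdots U_k^{a_k}\omega\in E\}$ has this density. Summing over $a$ and $t$ gives the lemma with $\gamma=\delta H^{-k}/2$.
\end{proof}

\subsection{Proof that Proposition \ref{MainProp} implies part (i)}

Fix $L\geq5$ as in Proposition \ref{MainProp} and put $d=d_0=DL$. Let $A$ be a subset of $\Z^{d'}$, $d'\geq d$, with $\delta^*(A)\geq\delta$. Furstenberg's correspondence principle \cite{F} gives a $\Z^{d'}$-action $T$ and a set $E$ with $\mu(E)\geq\delta$, such that $A$ contains a translate of $\{y_1,\dots,y_k\}$ whenever $\mu(\bigcap_iT^{-y_i}E)>0$. Regard $\Z^d$ as a coordinate sublattice of $\Z^{d'}$ and set
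\[
\Phi(m)=\mu\Bigl(\bigcap_iT^{-R_im}E\Bigr),\qquad m\in\Z^d.
\]

For $j\geq1$ let $\mathcal Z_j=\{m\in\Z^d:q_j\text{ divides }|m|^2\}$. This is a union of residue classes modulo $q_j$. Applying the convergence theorem on each class, we find that $\Phi1_{\mathcal Z_j}$ has a mean value $\mathfrak m_j$. It is the limit of the averages over large balls, and also over the annuli $\bigl||m|^2-\la^2\bigr|\leq2^{-j}\la^2$ as $\la\to\infty$.

We claim that
\begin{equation}\label{lower}
q_j\mathfrak m_j\gg\gamma H^{-d-1}
\end{equation}
uniformly in $j$. Lemma \ref{Rec} gives $\sum_{t\leq H}\Phi(tm)\geq\gamma$ for every $m$. The map $m\mapsto tm$ is injective and sends $\mathcal Z_j$ into itself, so
\[
\gamma\,|\{m\in\mathcal Z_j:|m|\leq N\}|\leq H\sum_{m\in\mathcal Z_j,\ |m|\leq HN}\Phi(m).
\]
As $d\geq5$, each $t\in\N$ has $\gg t^{d/2-1}$ representations as a sum of $d$ squares \cite{V}. The left side is therefore $\gg\gamma N^d/q_j$ for large $N$, and \eqref{lower} follows.

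Now let $q_j$ divide $\la^2$, and let $\la$ be large in terms of $j$ and $A$. The annulus contains $\asymp2^{-j}\la^d$ lattice points, and $\psi_{j,\la}$ is supported on $\asymp2^{-j}\la^2/q_j$ points. Hence
\[
\sum_m\Phi(m)\,\psi_{j,\la}(|m|^2-\la^2)\gg q_j\mathfrak m_j\la^{d-2}\gg\gamma H^{-d-1}\la^{d-2}.
\]
Choose $j$, depending only on $X$ and $\delta$, so large that this exceeds the error in Proposition \ref{MainProp}. Then $\Phi(m)>0$ for some $m$ with $|m|=\la$. By \eqref{copy}, part (i) holds with $q=\kappa_0q_j$.\qed

\subsection{Proof of part (ii)}

This construction goes back to \cite{E,B,Gr}. If $X$ is not spherical, then $|x|^2$ does not agree on $X$ with an affine function. So there are integers $c_i$ with
\[
\sum_ic_i=0,\qquad\sum_ic_ix_i=0,\qquad b:=\sum_ic_i|x_i|^2\neq0.
\]
Any isometric copy $\{y_i\}$ of $\la qX$ satisfies $\sum_ic_i|y_i|^2=\la^2q^2b$. Let $A$ be the set of $y\in\Z^d$ for which $\sqrt2\,|y|^2$ is within $(4\sum_i|c_i|)^{-1}$ of an integer. It has positive density by Weyl's theorem. If it contains such a copy, then $\sqrt2\,\la^2q^2b$ is within $1/4$ of an integer. For each $q$ this fails for infinitely many $\la^2\in\N$.\qed

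\section{Proof of Proposition \ref{MainProp}}\label{S4}

We begin by transferring Proposition \ref{Finite} to correlation sequences.

\begin{lem}\label{Period}
Let $R_1,\dots,R_k$ be admissible with respect to $\Pi$, and let $\Phi$ be a correlation sequence. Let $W$ be smooth and supported in $[-1,1]^{DL}$. For every $q\in\N$, $\xi\in\R^{DL}$ and symmetric integer $D\times D$ matrix $S$,
\[
q^{-DL}\Bigl|\sum_m\Phi(m)W\Bigl(\frac mq\Bigr)e\Bigl(\frac{m\cdot Sm}q+\xi\cdot m\Bigr)\Bigr|\ll\|W\|_{C^{DL+1}}\Bigl(\frac q{\gcd(q,\tr\Pi S)}\Bigr)^{-c_0L}.
\]
\end{lem}

\begin{proof}
Let $M=C_1q$, where $C_1$ is a large integer depending on the $R_i$. Identify $Y$ with the integer points of $(-M/2,M/2]^{DL}$. For each $\omega$ put $g_i(y)=f_i(T^y\omega)$, and multiply $g_1$ by the indicator function of $[1,q]^{DL}$. If $m\in[-q,q]^{DL}$ and $x+R_1m\in[1,q]^{DL}$, then all the points $x+R_im$ lie in the fundamental domain. By the invariance of $\mu$,
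\[
q^{DL}\Phi(m)=\int\sum_{x\in Y}\prod_ig_i(x+R_im)\,d\mu(\omega)\qquad\text{for }m\in[-q,q]^{DL}.
\]
Write $\xi=\alpha/M+O(1/M)$ with $\alpha$ integral, and absorb the remainder into $W$. By Fourier series, $W(m/q)$ is a linear combination of characters of $Y$ whose coefficients have absolute sum $\ll\|W\|_{C^{DL+1}}$. Now apply Proposition \ref{Finite} with the matrix $C_1S$.
\end{proof}

Return to $R_i=\rho(v_i)$ and $\Pi=I$, and take $c_0L\geq6$. Fix a smooth function $\chi$ that equals $1$ for $|m|\leq2$ and vanishes for $|m|\geq3$. Put
\[
s(\theta)=\sum_m\Phi(m)\chi(m/\la)e(\theta|m|^2).
\]
By Dirichlet's principle every $\theta$ can be written as $a/q+\tau$ with $(a,q)=1$, $q\leq\la$ and $|\tau|\leq1/(q\la)$. We claim that for any such representation
\begin{equation}\label{Weyl}
|s(\theta)|\ll\la^dq^{-3}(1+\la^2|\tau|)^{-3}.
\end{equation}

Suppose first that $t,q'\in\N$ and $a'\in\Z$ satisfy
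\begin{equation}\label{approx}
tq'\leq\la,\qquad(a',q')=1,\qquad|t^2\theta-a'/q'|\leq q'^{-2}.
\end{equation}
Fix a smooth $W_0\geq0$, supported in $[-1,1]^d$ and equal to $1$ on $[-1/2,1/2]^d$. In $s(\theta)$ substitute $m=m_0+ty$ and average over $y\in\Z^d$ with weights $W_0(y/q')$. Only $O(\la^d)$ values of $m_0$ contribute. For each of them $y\mapsto\Phi(m_0+ty)$ is a correlation sequence, and
\[
W_0(y/q')\,\chi((m_0+ty)/\la)\,e\bigl((t^2\theta-a'/q')|y|^2\bigr)=W(y/q')
\]
with $\|W\|_{C^{d+1}}\ll1$. The rest of the phase is $a'|y|^2/q'$ plus an affine function of $y$. Lemma \ref{Period} with $S=a'I$ gives $|s(\theta)|\ll\la^dq'^{-6}$.

We use this twice. The choice $t=1$, $q'=q$ gives $|s(\theta)|\ll\la^dq^{-6}$. Next suppose that $\Xi=\la^2|\tau|\geq4$. Since $\la/\Xi\geq q$, there is a multiple $t$ of $q$ in $[\la/\Xi,2\la/\Xi]$. Then $t^2\theta\equiv t^2\tau$ modulo $1$, and $q'=\lfloor1/(t^2|\tau|)\rfloor$ satisfies \eqref{approx} with $a'\equiv\pm1\pmod{q'}$. As $q'\geq\Xi/8$, we get $|s(\theta)|\ll\la^d\Xi^{-6}$. Together these bounds prove \eqref{Weyl}.

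The difference in Proposition \ref{MainProp} equals
\[
\int_0^1s(\theta)e(-\theta\la^2)\bigl(1-\widehat\psi_{j,\la}(\theta)\bigr)\,d\theta,\qquad\text{where}\quad\widehat\psi_{j,\la}(\theta)=\sum_t\psi_{j,\la}(t)e(-\theta t).
\]
As in \cite{LMNW}, we take absolute values inside and split the arcs by their denominators. If $q$ divides $q_j$, then $|1-\widehat\psi_{j,\la}(a/q+\tau)|\ll2^{-j}\la^2|\tau|$. If it does not, then $q>2^j$ and we use $|\widehat\psi_{j,\la}|\leq1$. By \eqref{Weyl} the integral is
\[
\ll\la^d\sum_{q\mid q_j}q^{-2}\int_\R\frac{2^{-j}\la^2|\tau|}{(1+\la^2|\tau|)^3}\,d\tau+\la^d\sum_{q>2^j}q^{-2}\int_\R\frac{d\tau}{(1+\la^2|\tau|)^3}\ll2^{-j}\la^{d-2}.
\]
This completes the proof.\qed

\section{Proof of Proposition \ref{Finite}}\label{S5}

Let $\delta>0$ be the left side of \eqref{finite}. Call a quantity \emph{large} if it is at least $C_L^{-1}\delta^C$, where $C$ depends only on the matrices $R_i$ and $\Pi$, and $C_L$ may also depend on $L$. It is essential that $C$ does not depend on $L$. We must show that $(M/\gcd(M,\tr\Pi S))^{-L}$ is large.

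Write $e_M(t)=e(t/M)$ and $V=Y\times Y$. Points of $V$ are denoted $z=(x,m)$ and $z'=(x',m')$, and we put $\ph_i(z)=x+R_im$. The Gowers norms on $Y$ are given by
\[
\|f\|_{U^s}^{2^s}=\E_{y,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}f(y),\qquad\Delta_hf(y)=f(y+h)\overline{f(y)}.
\]

\subsection{Lowering the degree}

If $P$ is a polynomial of degree $s$, then $P(2y)-2^sP(y)$ has lower degree, while its linear part is a non-zero multiple of that of $P$ when $s\geq2$. The next lemma, proved at the end of the section, is a version of this remark for arbitrary functions.

\begin{lem}\label{Hom}
Let $|f|\leq1$ on $Y$ and $s\geq1$. For $a=(a_0,\dots,a_{2^s})\in Y^{2^s+1}$ put
\[
f^a(y)=f(2y+a_0)\prod_{\nu=1}^{2^s}\overline{f(y+a_\nu)}.
\]
Then $\E_a\|f^a\|_{U^s}^{2^s}\geq\bigl(\|f\|_{U^{s+1}}^{2^{s+1}}\bigr)^{4^s}$.
\end{lem}

By a \emph{system} we mean a function on $V\times V$ given in the form
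\[
F(z,z')=e_M(\kappa\,m\cdot Sm'+\alpha\cdot m+\alpha'\cdot m'+\alpha'')\prod_{i=1}^kf_i(\ph_iz,\ph_iz').
\]
Here $|f_i|\leq1$, the parameters $\alpha,\alpha',\alpha''$ are arbitrary, and $\kappa$ is a non-zero integer bounded in terms of $k$.

There is a system with $|\E F|$ large. Indeed, let $F_0(z)$ be the function averaged in \eqref{finite}. Then
\[
F_0(z+z'+t_1)\,\overline{F_0(z+t_2)}\;\overline{F_0(z'+t_3)}
\]
is a system with $\kappa=2$, and its average over $z,z',t_1,t_2,t_3\in V$ has modulus $\delta^3$. It remains to fix $t_1,t_2,t_3$ suitably.

Given $2\leq s<k$ and $u=(u_0,\dots,u_{2^s})\in(V\times V)^{2^s+1}$, define
\[
F^u(z,z')=F\bigl((z,2z')+u_0\bigr)\prod_{\nu=1}^{2^s}\overline{F\bigl((z,z')+u_\nu\bigr)}.
\]
This is again a system. Each $f_i$ is replaced by a product of the same shape, and $\kappa$ is replaced by $(2-2^s)\kappa\neq0$. We call this a \emph{move in $z'$}. A \emph{move in $z$} is defined in the same way, with $(2z,z')$ in place of $(z,2z')$. We will make fewer than $2k^2$ moves in all, so $\kappa$ stays bounded.

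Let $F_{(l)}$ denote $F$ with the factor $f_l$ omitted. The \emph{$l$-th dual function} of $F$ is
\[
\D(y,y')=\E_{\ph_lz=y,\ \ph_lz'=y'}\,F_{(l)}(z,z').
\]
Thus $\E F=\E f_l\D$, and this identity persists if $f_l$ is replaced by any other function. Working with dual functions in order to lower the degree is an idea of Peluse and Prendiville \cite{PP}; see also \cite{Ma}.

\begin{lem}\label{Lower}
Let $F$ be a system with $|\E F|$ large, and let $1\leq l\leq k$. After $k-2$ suitable moves in $z'$ we reach a system whose $l$-th dual function has $\E_y\|\D(y,\cdot)\|_{U^2}^4$ large. The same holds with moves in $z$ and $\E_{y'}\|\D(\cdot,y')\|_{U^2}^4$.
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first statement. The quantity
\[
\E|\D|^2=\E_{z,z'}\,\overline{\D(\ph_lz,\ph_lz')}\,F_{(l)}(z,z')
\]
is at least $|\E F|^2$, so it is large. Fix $z$, and put $y=\ph_lz$. As a function of $z'$, the factor $f_i$ is invariant under the subgroup $\{(-R_ih,h):h\in Y\}$, and the phase is invariant under $\{(h,0):h\in Y\}$. The images of these subgroups under $\ph_l$ are $(R_l-R_i)Y$ and $Y$.

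Apply the Cauchy--Schwarz inequality once for each of these $k$ subgroups, as in the usual box norm inequality. The $2^k$-th power of the modulus of the average over $z'$ is then at most
\[
\E_{h_i\in(R_l-R_i)Y,\ i\neq l}\,\Bigl|\E_{y'}\Bigl(\prod_{i\neq l}\Delta_{h_i}\Bigr)\D(y,\cdot)(y')\Bigr|^2.
\]
The subgroup $(R_l-R_i)Y$ has index at most $|\det(R_l-R_i)|^L$ in $Y$. Extending each $h_i$ to all of $Y$, we conclude that $\E_y\|\D(y,\cdot)\|_{U^k}^{2^k}$ is large.

Now suppose that $\E_y\|\D(y,\cdot)\|_{U^{s+1}}^{2^{s+1}}$ is large for some $s\geq2$. By Lemma \ref{Hom} and Jensen's inequality, there is $a\in Y^{2^s+1}$ for which $\E_y\|\D(y,\cdot)^a\|_{U^s}^{2^s}$ is large. Choose $u_0,\dots,u_{2^s}$ independently, with $u_\nu$ uniform in
\[
\{(t,t')\in V\times V:\ \ph_lt=0,\ \ph_lt'=a_\nu\}.
\]
If $\ph_lz=y$ and $\ph_lz'=y'$, then the arguments of the factors of $(F_{(l)})^u(z,z')$ are independent and uniformly distributed on their fibers. Hence $\E_u(F_{(l)})^u(z,z')=\D(y,\cdot)^a(y')$. Writing $\D_u$ for the $l$-th dual function of $F^u$, we obtain
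\[
\E_u\D_u(y,y')=\D(y,\cdot)^a(y').
\]
By convexity, $\E_y\|\D_u(y,\cdot)\|_{U^s}^{2^s}$ is large for some $u$. Repeat this for $s=k-1,\dots,2$.
\end{proof}

\subsection{Linearity in the second variable}

Call the factor $f_i$ \emph{linear} if
\[
f_i(y,y')=b_i(y)\,e_M(\xi_i(y)\cdot y')
\]
for some functions $b_i$ and $\xi_i:Y\to Y$. Both kinds of move preserve this property.

For $l=1,\dots,k$ in turn, apply Lemma \ref{Lower} with moves in $z'$. The largest modulus of a Fourier coefficient of $\D(y,\cdot)$ is at least $\|\D(y,\cdot)\|_{U^2}^4$. Choosing such a coefficient for each $y$, we may replace $f_l$ by a linear factor for which $\E f_l\D$ is large. We end with a system in which every factor is linear and $|\E F|$ is large.

\subsection{Additivity in the first variable}

Let $n_0$ be a positive integer depending only on the $R_i$ and $\Pi$, to be specified in the next subsection. For a linear factor define
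\[
\Gamma_i=\{(y,\xi_i(y)):b_i(y)\neq0\},\qquad Z_i=\{\zeta\in Y:(0,\zeta)\in n_0\Gamma_i-n_0\Gamma_i\},
\]
where $n_0\Gamma_i$ is the $n_0$-fold sumset. Call the factor \emph{tame} if $|Z_i|$ is at most the reciprocal of a large quantity.

Moves in $z$ preserve tameness. Such a move replaces $\xi_i(y)$ by $\xi_i(2y+a_0)-\sum_\nu\xi_i(y+a_\nu)$ for some $a_\nu\in Y$, and the new $b_i$ vanishes unless all these arguments lie in the support of the old one. Each element of the new $Z_i$ is therefore a signed sum of $2^s+1$ elements of the old one.

We now make $f_1,\dots,f_k$ tame in turn, by an argument modelled on Gowers \cite{Go}. At step $l$, apply Lemma \ref{Lower} with moves in $z$. All factors are linear, so
\[
F_{(l)}(z,z')=B(z)\,e_M(\eta(z)\cdot x'+\eta'(z)\cdot m')
\]
with $|B|\leq1$. Substituting $x'=y'-R_lm'$ and averaging over $m'$ gives
\[
\D(y,y')=\sum_{\xi\in Y}w(y,\xi)\,e_M(\xi\cdot y'),\qquad w(y,\xi)=\E_{\ph_lz=y}\,B(z)\,1_{\eta(z)=\xi,\ \eta'(z)=R_l^T\xi}.
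\]
In particular $\sum_\xi|w(y,\xi)|\leq1$ for each $y$. The large quantity supplied by Lemma \ref{Lower} is
\[
\varepsilon=|Y|^{-3}\sum_{p_1+p_2=p_3+p_4}w(p_1)w(p_2)\overline{w(p_3)w(p_4)},
\]
where the $p_\nu$ range over $Y\times Y$. Since $\sum_p|w(p)|\leq|Y|$, quadruples with some $|w(p_\nu)|<\varepsilon/8$ contribute at most $\varepsilon/2$. So the set $\Sigma=\{p:|w(p)|\geq\varepsilon/8\}$ contains at least $\varepsilon|Y|^3/2$ additive quadruples. It has at most $8/\varepsilon$ points above each $y$.

The Balog--Szemer\'edi--Gowers theorem \cite{TV} says that a set $\Sigma$ with at least $|\Sigma|^3/K$ additive quadruples, $K\geq2$, has a subset of size at least $K^{-O(1)}|\Sigma|$ whose difference set has size at most $K^{O(1)}|\Sigma|$. Apply this and keep one point above each available $y$. We obtain a graph $\Gamma=\{(y,\xi(y))\}\subseteq\Sigma$ such that both $|\Gamma|/|Y|$ and $|\Gamma|/|\Gamma-\Gamma|$ are large.

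Replace $f_l$ by $b(y)e_M(-\xi(y)\cdot y')$, where $b$ vanishes off the domain of $\Gamma$ and $b(y)w(y,\xi(y))=|w(y,\xi(y))|$ on it. Then $\E f_l\D\geq\varepsilon|\Gamma|/(8|Y|)$ is large. Because $\Gamma_l$ is a graph, the translates $\Gamma_l+(0,\zeta)$ with $\zeta\in Z_l$ are disjoint. The Pl\"unnecke--Ruzsa inequality \cite{TV} now gives
\[
|Z_l|\leq\frac{|(n_0+1)\Gamma_l-n_0\Gamma_l|}{|\Gamma_l|}\leq\Bigl(\frac{|\Gamma-\Gamma|}{|\Gamma|}\Bigr)^{2n_0+1},
\]
so the new factor is tame.

After $k$ steps every factor is tame and $|\E F|$ is large. Averaging over $z'$, we find a set $\mathcal E\subseteq V$ of large density such that every $z=(x,m)\in\mathcal E$ has $b_i(\ph_iz)\neq0$ for all $i$, and
\begin{equation}\label{rel}
\sum_i\xi_i(\ph_iz)=0,\qquad\sum_iR_i^T\xi_i(\ph_iz)=-\kappa Sm-\alpha'.
\end{equation}

\subsection{Taking a trace}

If the $\xi_i$ were linear maps, we could multiply \eqref{rel} by $\Pi$, take traces, and deduce from \eqref{adm} that $\kappa\tr\Pi S=0$ modulo $M$. Tameness allows us to imitate this.

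View $Y$ as $G^D$, where $G=(\Z/M\Z)^L$. For $a\in\Z^D$, $h\in G$ and $\xi\in Y$, write $ah=(a_1h,\dots,a_Dh)\in Y$ and $\langle a,\xi\rangle=\sum_\mu a_\mu\xi^{(\mu)}\in G$. For $p=(a,b)\in\Z^D\times\Z^D$ put $ph=(ah,bh)\in V$ and $\ph_ip=a+R_ib$. Then \eqref{rel} implies
\begin{equation}\label{rel2}
\sum_i\langle\ph_ip',\xi_i(\ph_iz)\rangle=-\langle b',\kappa Sm+\alpha'\rangle\qquad\text{for all }z\in\mathcal E\text{ and }p'=(a',b').
\end{equation}
For $1\leq\nu\leq D$ define
\[
p_\nu=(0,e_\nu),\qquad p_\nu'=(0,\Pi e_\nu),\qquad p_{D+\nu}=(e_\nu,0),\qquad p_{D+\nu}'=(-r\Pi e_\nu,0).
\]
By \eqref{adm}, for every $i$,
\begin{equation}\label{null}
\sum_{\nu=1}^{2D}(\ph_ip_\nu')(\ph_ip_\nu)^T=R_i\Pi R_i^T-r\Pi=0.
\end{equation}
We take $n_0$ to be an upper bound for the sums $\sum_\nu|(\ph_ip'_\nu)_\mu|$, over all $i$ and $\mu$.

By averaging, there are $t_1,\dots,t_{2D}\in V$ such that
\[
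G_0=\{h\in G:\ z_\nu(h):=t_\nu+p_\nu h\in\mathcal E\text{ for all }\nu\}
\]
has density at least $(|\mathcal E|/|V|)^{2D}$ in $G$. Fix $h_0\in G_0$ and let $h\in G_0$. Apply \eqref{rel2} with $p'=p'_\nu$ at $z_\nu(h)$ and at $z_\nu(h_0)$, subtract, and sum over $\nu$. The result is
\[
-\kappa(\tr\Pi S)(h-h_0)=\sum_{i=1}^k\sum_{\mu=1}^D\zeta_{i,\mu}^{(\mu)},
\]
where
\[
\zeta_{i,\mu}=\sum_{\nu=1}^{2D}(\ph_ip_\nu')_\mu\bigl[\xi_i(\ph_iz_\nu(h))-\xi_i(\ph_iz_\nu(h_0))\bigr].
\]
The same combination of the arguments of $\xi_i$ is $\sum_\nu(\ph_ip'_\nu)_\mu(\ph_ip_\nu)(h-h_0)$, which vanishes by \eqref{null}. Hence $\zeta_{i,\mu}\in Z_i$.

It follows that $\kappa(\tr\Pi S)h$ takes at most $\prod_i|Z_i|^D$ values on $G_0$. On the other hand, multiplication by $\kappa\tr\Pi S$ is an endomorphism of $G$ whose image has at least $|\kappa|^{-L}(M/\gcd(M,\tr\Pi S))^L$ elements. Its fibers have equal size, so
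\[
\frac{|G_0|}{|G|}\,|\kappa|^{-L}\Bigl(\frac M{\gcd(M,\tr\Pi S)}\Bigr)^L\leq\prod_i|Z_i|^D.
\]
Since $G_0$ has large density and every factor is tame, Proposition \ref{Finite} follows.\qed

\begin{proof}[Proof of Lemma \ref{Hom}]
Let $\mathcal P$ be the class of functions on $Y$ whose Fourier coefficients are non-negative and have sum at most $1$. It is closed under products. Let $f_1,f_2\in\mathcal P$ and put $t=\E f_1\overline{f_2}=\sum_\xi\widehat f_1(\xi)\widehat f_2(\xi)$. Since $\sum_\xi(\widehat f_1(\xi)\widehat f_2(\xi))^{1/2}\leq1$, some $\xi$ has $\widehat f_1(\xi)\widehat f_2(\xi)\geq t^2$. Keeping only the contribution of the frequency $2\xi$, we get
\begin{equation}\label{atom}
\E_hf_1(2h)\overline{f_2(h)}^{\,2}\geq\widehat f_1(\xi)\widehat f_2(\xi)^2\geq t^4.
\end{equation}

Put $\beta(h_1,\dots,h_s)=\E_y\Delta_{h_1}\cdots\Delta_{h_s}f(y)$. In each variable separately $\beta$ is an autocorrelation of a function bounded by $1$, so it lies in $\mathcal P$. For $0\leq i\leq s$ let
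\[
\gamma_i=\E_h\,\beta(2h_1,\dots,2h_i,h_{i+1},\dots,h_s)\,\overline{\beta(h_1,\dots,h_s)}^{\,2^i}.
\]
Applying \eqref{atom} in the variable $h_i$, and then Jensen's inequality in the others, gives $\gamma_i\geq\gamma_{i-1}^4$. Finally, $\gamma_0=\|f\|_{U^{s+1}}^{2^{s+1}}$, and averaging over each $a_\nu$ separately shows that $\gamma_s=\E_a\|f^a\|_{U^s}^{2^s}$.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{S6}

We may assume that $k=|X|\geq2$. The set $X$ has an algebraic center and radius. After a translation and a dilation we may therefore take $X=\{v_1,\dots,v_k\}$, where $|v_i|^2=r\in\N$ and all coordinates lie in the ring of integers $\mathcal O$ of a number field $K\subseteq\R$. Put $d=2^nL$. As before, $\{x+\rho(v_i)m\}_i$ is an isometric copy of $|m|X$ for $m\in\R^d$.

\subsection{Continuity in the scale}

Let $D=2^n[K:\mathbb Q]$, and fix a $\Z$-basis of $\mathcal O^{2^n}$. It determines an additive isomorphism $\iota:\Z^{DL}\to\mathcal O^d\subseteq\R^d$, and integer matrices $R_i$ with $\iota(R_iy)=\rho(v_i)\iota(y)$. For $\beta\in\mathcal O$ let $S_\beta$ be the matrix of the form $\Tr_{K/\mathbb Q}(\beta\,m\cdot m')$ on $\mathcal O^{2^n}$.

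The matrix $S_1$ is non-singular, $R_i^TS_1=S_1R_i$, and $R_i^2=rI$. Also $(R_i-R_l)^2$ is multiplication by $|v_i-v_l|^2$. Hence the $R_i$ are admissible with respect to $\Pi=(\det S_1)S_1^{-1}$, and
\[
\tr\Pi S_\beta=2^n(\det S_1)\Tr\beta.
\]

Let $E$ be a measurable subset of a flat torus of dimension at least $d$, with probability measure $\mu$. Let $\R^d$ act by translation in the first $d$ coordinates, and put
\begin{equation}\label{torus}
\Phi(m)=\mu\{x:\ x+\rho(v_i)m\in E\text{ for all }i\}.
\end{equation}
This is a continuous function of $m\in\R^d$. We claim that for $L$ large enough,
\begin{equation}\label{decay}
\Bigl|\int_{\R^d}\Phi(\la m)\chi(m)e(\theta|m|^2)\,dm\Bigr|\ll(1+|\theta|)^{-3}
\end{equation}
uniformly in $\la$, $E$ and the torus.

We may assume that $\theta$ is large and positive. Every real number field is generated by a Pisot number \cite{Sa}. Taking a power of it, we find $\beta\in\mathcal O$ with $\beta\asymp\theta^{1/2}$ and $|\sigma(\beta)|\leq\beta^{-\eta}$ for all embeddings $\sigma$ other than the identity. Here $0<\eta\leq1$ depends only on $K$. The integer $\tr\Pi S_\beta$ is non-zero and $O(\beta)$, so some prime $q\in[\beta^\eta,2\beta^\eta]$ does not divide it. Put $\epsilon=(\beta/(q\theta))^{1/2}$, so that $\epsilon q\ll1$.

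In \eqref{decay} substitute $m=m_0+\epsilon\iota(y)$, and average over $y\in\Z^{DL}$ with smooth weights $W_0(y/q)$ as in Section \ref{S4}. Then $m_0$ ranges over a bounded set, and $y\mapsto\Phi(\la m_0+\la\epsilon\iota(y))$ is a correlation sequence for the $R_i$. The quadratic part of the phase is
\[
\frac\beta q|\iota(y)|^2=\frac{y\cdot S_\beta y}q-\frac1q\sum_{\sigma\neq\mathrm{id}}\sigma(\beta)\,\sigma(|\iota(y)|^2).
\]
The last term is a real quadratic form in $y$ with coefficients $O(q^{-2})$. It can be absorbed into the smooth weight, along with $\chi$. Lemma \ref{Period} bounds the integral by $O(q^{-c_0L})=O(\theta^{-c_0\eta L/2})$, which proves \eqref{decay}.

Let $\Lambda(\la)$ be the mean of $\Phi$ on the sphere $|m|=\la$. The image of $\Phi(\la m)\chi(m)\,dm$ under $m\mapsto|m|^2$ has a continuous density. On $[1,4]$ it is a constant multiple of $u^{d/2-1}\Lambda(\la\sqrt u)$, and by \eqref{decay} it is Lipschitz with constant $O(1)$. Consequently
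\begin{equation}\label{Lip}
|\Lambda(\la')-\Lambda(\la)|\ll\la'/\la-1\qquad\text{for }\la\leq\la'\leq2\la.
\end{equation}

\subsection{Proof that \eqref{Lip} implies Theorem \ref{Thm2}}

Let $A$ lie in a space of dimension at least $d$, with $\delta^*(A)>\delta>0$. Choose cubes $Q_\nu$ with sides $\ell_\nu\to\infty$ in which $A$ has density at least $\delta$. View $Q_\nu$ as a torus, and define $\Phi_\nu$ by \eqref{torus} with $E=E_\nu=A\cap Q_\nu$. Passing to a subsequence, we may assume that $\Phi_\nu$ has a weak-$*$ limit $\Phi_\infty$ in $L^\infty(\R^d)$.

We first check that $\Phi_\infty$ has a mean value. Let $\mathcal G$ be the countable group generated by the sets $\rho(v_i)\Z^d$. Choose $x\in Q_\nu$ and $m_0\in[0,1)^d$ uniformly at random, and consider the array
\[
\omega_{i,y}=1_{E_\nu}(x+\rho(v_i)m_0+y),\qquad1\leq i\leq k,\ y\in\mathcal G.
\]
Its law is invariant under shifts by $\mathcal G$. For a weak limit $\mu_\infty$ of these laws and $m\in\Z^d$,
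\[
\int_{[0,1)^d}\Phi_\infty(m+m_0)\,dm_0=\mu_\infty\{\omega:\ \omega_{i,\rho(v_i)m}=1\text{ for all }i\}.
\]
By the convergence theorem, the averages of $\Phi_\infty$ over large balls converge to a number $\mathfrak m$. So do its averages over the annuli $\la\leq|m|\leq(1+\epsilon)\la$, for each fixed $\epsilon>0$. Lemma \ref{Rec} gives $\sum_{t\leq H}\Phi_\nu(tm)\geq\gamma$ for all $\nu$ and $m$, and hence $\mathfrak m\geq\gamma/H$.

Choose $\epsilon$ so small that the right side of \eqref{Lip}, with its implied constant, is at most $\mathfrak m/4$ on these annuli. For every sufficiently large $\la$, the average of $\Phi_\infty$ over the annulus exceeds $3\mathfrak m/4$. Fix such a $\la$. For all large $\nu$, the mean of $\Phi_\nu$ on the sphere $|m|=\la$ then exceeds $\mathfrak m/2$, so $\Phi_\nu(m)>\mathfrak m/2$ at some point of that sphere. Configurations that wrap around the torus contribute only $O(\la/\ell_\nu)$ to $\Phi_\nu(m)$. Taking $\nu$ large, we obtain an isometric copy of $\la X$ in $A$.\qed

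\end{document}
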